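\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{question}{Question}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\qf}[1]{\lfloor #1^2/4\rfloor}

\title{Automorphism Groups of Finite $p$-Groups\\ with Any Given Number of Generators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Helleloid and Martin proved that, among the $p$-groups with $d$ generators and lower $p$-length at most $n$, almost all have a $p$-group as automorphism group when one of $p$, $d$, $n$ is large and $d$ is not too small. We find the exact range of this statement. For $d,n\ge2$ the proportion tends to $1$ as $p+d+n\to\infty$, except that it tends to $0$ when $(d,n)$ is $(2,2)$ or $(3,2)$. We then replace the length by the order. For every fixed $d\ge 2$, almost all $d$-generator groups of order $p^m$ have a $p$-group as automorphism group, and for odd $p$ we determine the exponential rate of convergence. On the way we show that there are $p^{(d-1)m^2/2+o(m^2)}$ such groups, closing the gap between two bounds of Jaikin-Zapirain.
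\end{abstract}

\section*{Notation and Terminology}

\begin{itemize}
\item $d(G)$ is the least number of generators of $G$, and a \emph{$d$-generator group} is one with $d(G)=d$. Groups are counted up to isomorphism.
\item $G_1=G$, $G_{i+1}=G_i^p[G_i,G]$ is the lower $p$-series, and the \emph{lower $p$-length} is the number of its non-trivial terms. The lower central series is written $\gamma_i(G)$.
\item A finite $p$-group $G$ is \emph{$p'$-symmetric} if $\Aut(G)$ is not a $p$-group.
\item $F$ is the free group on $x_1,\dots,x_d$, where $d\ge2$. We put $V_i=F_i/F_{i+1}$, $V=V_1$ and $d_i=\dim V_i$.
\item $L_i$ is the component of degree $i$ of the free Lie algebra on $V$ over $\F_p$. Its dimension is $l_i=\frac1i\sum_{j\mid i}\mu(i/j)d^j$.
\end{itemize}

\section{Introduction}

Small $p$-groups of odd order nearly always have automorphisms of order prime to $p$, but large ones are expected to have none. There are two natural ways to make this precise. One can sort the groups by generator number and lower $p$-length, or one can sort them by order.

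\subsection{Earlier Work}

Let $r_{p,d,n}$ be the proportion of $d$-generator $p$-groups of lower $p$-length at most $n$ whose automorphism group is a $p$-group. Following an announcement by Martin~\cite{mar}, Helleloid and Martin~\cite{hm} proved that $r_{p,d,n}\to1$ in three situations:
\begin{itemize}
\item $d\to\infty$, with $p$ and $n\ge2$ fixed;
\item $n\to\infty$, with $p$ and $d\ge5$ fixed;
\item $p\to\infty$, with $n=2$ and $d\ge10$, or $n\ge3$ and $d\ge6$, or $n\ge10$ and $d\ge5$.
\end{itemize}
Helleloid's thesis~\cite[Theorem 2.1]{hel} gives a revised account, with more restrictive conditions in the third case when $n=3,4$, and leaves open which conditions are really needed. (The case $n=2$ is printed there without the hypothesis $d\ge10$, which the proof uses.) Neither proof covers two, three or four generators.

Mann~\cite[Question 9]{man} asked the corresponding question for all groups of a given order $p^m$. Su and Xia~\cite{sx} and Li and Qiao~\cite{lq} have recently shown that almost all of these have lower $p$-length $2$. Together with the stabilizer estimates of Bl\"aser, Li, Qiao and Rogovskyy~\cite{blqr} and of~\cite{sx}, this answers Mann's question positively. However, a typical group of order $p^m$ has about $2m/3$ generators, so those results give no information when $d$ is fixed. For fixed $d$, even the number $f_d(p^m)$ of $d$-generator groups of order $p^m$ has been known only roughly. Mann~\cite{man2} showed that its logarithm is quadratic in $m$, and the best bounds we know are those of Jaikin-Zapirain~\cite{jai}:
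\begin{equation}\label{jaikin}
p^{(d-1)m^2/4+o(m^2)}\le f_d(p^m)\le p^{(d-1)m^2/2+o(m^2)}.
\end{equation}

\subsection{The Main Theorems}

Our first theorem gives the whole range of the Helleloid--Martin theorem, uniformly in all three parameters. If $d=1$ or $n=1$, the groups are cyclic or elementary abelian, so we exclude these cases.

\begin{thm}\label{lengththm}
Let $d,n\ge2$.
\begin{enumerate}
\item[(a)] As $p+d+n\to\infty$ through triples with $(d,n)\ne(2,2),(3,2)$, we have $r_{p,d,n}\to1$. For these triples $1-r_{p,d,n}=O(p^{-1}\log p)$, with an absolute constant.
\item[(b)] If $d+n$ exceeds an absolute constant, then $1-r_{p,d,n}\le p^{-d_nd_{n-1}/100}$ for all $p$, and $1-r_{p,d,n}\ge p^{-d_nd_{n-1}}$ for all odd $p$.
\item[(c)] We have $r_{p,2,2}=0$ for odd $p$, and $r_{p,3,2}=O(1/p)$.
\end{enumerate}
\end{thm}

The second theorem uses the order in place of the length.

\begin{thm}\label{orderthm}
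Fix $d\ge2$. Let $s_{p,d,m}$ be the proportion of $d$-generator groups of order $p^m$ whose automorphism group is a $p$-group. Put $c_2=1/4$, and $c_d=1/2$ for $d\ge3$. As $m\to\infty$, uniformly in $p$,
\[
1-s_{p,d,m}\le p^{-(c_d+o(1))m^2},
\]
and equality holds for odd $p$. In particular $s_{p,d,m}\to1$.
\end{thm}

The lower bound in (\ref{jaikin}) is too weak to prove this, so we replace it by a sharp one.

\begin{thm}\label{countthm}
Fix $d\ge2$. As $m\to\infty$, uniformly in $p$, we have $f_d(p^m)=p^{(d-1)m^2/2+o(m^2)}$.
\end{thm}

\subsection{An Outline of the Proofs}

As in~\cite{hm}, we represent groups by normal subgroups of $F/F_{n+1}$. The argument there first shows that nearly all of these subgroups lie in the last layer $V_n$, and this is the step that needs $d\ge5$. We avoid it by counting directly the normal subgroups that are invariant under one automorphism of order prime to $p$. They are built one layer at a time, as in the $p$-group generation algorithm~\cite{obr}, and the $i$-th step is a choice of submodule in a module that embeds in $V_i$. This is done in Section~\ref{s_normal}, after preliminaries in Section~\ref{s_series}. It proves Theorem~\ref{lengththm} for all but seven pairs $(d,n)$, and those are treated in Section~\ref{s_small}.

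For the lower bound in Theorem~\ref{countthm}, we find near the top of $F$ a section that is a free module over a truncated free algebra, and we count its submodules (Section~\ref{s_lower}). Submodules have been used to produce many normal subgroups by Barnea and Schlage-Puchta~\cite{bsp}, and the submodules of free modules over free algebras were studied by Reineke~\cite{rei}. Section~\ref{s_upper} bounds the number of $p'$-symmetric groups of order $p^m$. It uses an equivariant form of the bound of Gasch\"utz, Neub\"user and Yen~\cite{gny} on the Schur multiplier. Appendix~\ref{a_estimates} contains the numerical estimates.

\section{The Lower $p$-Series of a Free Group}\label{s_series}

This section recalls the structure of $F/F_{n+1}$ and examines how a single automorphism acts on its layers.

\subsection{Normal Subgroups and Automorphisms}

The following facts are proved in \cite[Proposition 3.1 and Theorems 3.7, 3.8, 4.8, 4.9]{hel}; see also~\cite{bk} and \cite[Chapter VIII]{hb}.

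\begin{prop}\label{facts}
Let $n\ge2$ and $\Gamma=F/F_{n+1}$.
\begin{enumerate}
\item We have $[F_i,F_j]\le F_{i+j}$ and $F_i=\gamma_1(F)^{p^{i-1}}\gamma_2(F)^{p^{i-2}}\cdots\gamma_i(F)$.
\item The $\GL(V)$-module $V_i$ has the same composition factors as $L_1\oplus\cdots\oplus L_i$, so $d_i=l_1+\cdots+l_i$. The image of $\gamma_i(F)$ in $V_i$ is isomorphic to $L_i$. For $i\ge2$, taking $p$-th powers gives an injective homomorphism $\pi:V_i\to V_{i+1}$.
\item For odd $p$ we may identify $V_i$ with $L_1\oplus\cdots\oplus L_i$ so that $\pi$ is the inclusion and commutation with $x_j$ is the Lie bracket with $x_j$.
\item The map $N\mapsto\Gamma/N$ is a bijection from the $\Aut(\Gamma)$-orbits of normal subgroups $N\le\Gamma_2$ to the $d$-generator $p$-groups of lower $p$-length at most $n$. Every automorphism of $\Gamma/N$ lifts to $\Gamma$.
\item The map $\Aut(\Gamma)\to\GL(V)$ is onto. Its kernel is a $p$-group that acts trivially on $V_1,\dots,V_n$.
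\end{enumerate}
\end{prop}

In particular, the subgroups $N\le\Gamma_n$ are the subspaces of $V_n$, and for these $\Gamma/N$ is $p'$-symmetric exactly when the stabilizer of $N$ in $\GL(V)$ is not a $p$-group. Counting the subspaces of dimension $\lfloor d_n/2\rfloor$ shows that the number $T_{p,d,n}$ of $d$-generator $p$-groups of lower $p$-length at most $n$ satisfies
\begin{equation}\label{total}
T_{p,d,n}\ge p^{\qf{d_n}-d^2}.
\end{equation}

\begin{lem}\label{sigmalem}
There is a set $\Sigma$ of at most $2d^3p^{d-1}\log_2p$ automorphisms of $\Gamma$, each of prime order different from $p$, with the following property. Every $p'$-symmetric $d$-generator group of lower $p$-length at most $n$ is isomorphic to $\Gamma/N$ for some $N\le\Gamma_2$ that is invariant under a member of $\Sigma$.
\end{lem}

\begin{proof}
From each conjugacy class of subgroups of $\GL(V)$ of prime order $q\ne p$, choose one subgroup and a generator of it. Lift this generator to an element of order $q$ in $\Aut(\Gamma)$. Let $\Sigma$ consist of these lifts.

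If $\Gamma/N$ is $p'$-symmetric, the stabilizer of $N$ in $\Aut(\Gamma)$ has a subgroup $Q$ of prime order $q\ne p$. After conjugating, $Q$ has the same image in $\GL(V)$ as $\langle\sigma\rangle$ for some $\sigma\in\Sigma$. Both are Sylow $q$-subgroups of the preimage of this image, so they are conjugate. This gives the stated property.

An element $g\in\GL(V)$ of order $q$ is determined up to conjugacy by its characteristic polynomial, so there are at most $\min(p,q)^d$ classes of them. If $\lambda\ne1$ is an eigenvalue of $g$ and $g^a$ is conjugate to $g$, then $\lambda^a$ is also an eigenvalue. Hence the generators of $\langle g\rangle$ meet at least $(q-1)/d$ classes, and there are at most $d\min(p,q)^d/(q-1)\le2dp^{d-1}$ classes of subgroups of order $q$. Finally, at most $d^2\log_2p$ primes divide $|\GL(V)|$.
\end{proof}

\subsection{Eigenspaces and Invariant Subspaces}

Let $h$ be a linear transformation of an $\F_p$-space $M$. Eigenvalues are always taken in $\overline{\F}_p$. The \emph{type} of $h$ on $M$ is the partition $\alpha$ of $\dim M$ whose parts are the non-zero numbers
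\[
\dim\ker(h-\lambda)^j-\dim\ker(h-\lambda)^{j-1}\qquad(\lambda\in\overline{\F}_p,\ j\ge1).
\]
Its largest part is the largest dimension of an eigenspace, and $\sum\alpha_i^2$ is the dimension of the centralizer of $h$ in $\mathrm{End}(M)$. For semisimple $h$ the parts are just the multiplicities of the eigenvalues. Put
\[
e(h,M)=\sum_i\qf{\alpha_i},
\]
and let $S(h,M)$ be the number of $h$-invariant subspaces of $M$. The function $\qf{t}$ is convex on the integers. So, among partitions with parts at most $t$, the largest value of $e$ comes from taking as many parts equal to $t$ as possible and one part for the remainder.

\begin{lem}\label{sublem}
If $h$ is semisimple, then $S(h,M)\le2^{\dim M}p^{e(h,M)}$. In general $S(h,M)=O(p^{e(h,M)})$, with a constant depending only on $\dim M$.
\end{lem}

\begin{proof}
Both sides are multiplicative over the primary components of $M$. Consider a component belonging to an irreducible polynomial of degree $u$, and let $Q=p^u$. In the semisimple case its submodules are the subspaces of some $\F_Q^t$, and counting echelon forms shows that there are at most $2^tQ^{\qf{t}}$ of them. In general, let $\alpha$ list the parts coming from one root of the polynomial. Birkhoff's formula \cite[Theorem 6.1]{hel} gives the number of submodules with corresponding partition $\beta\subseteq\alpha$ as
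\[
\prod_i\genfrac{[}{]}{0pt}{}{\alpha_i-\beta_{i+1}}{\beta_i-\beta_{i+1}}_Q Q^{\beta_{i+1}(\alpha_i-\beta_i)}=O\bigl(Q^{\sum_i\beta_i(\alpha_i-\beta_i)}\bigr),
\]
and $\beta_i(\alpha_i-\beta_i)\le\qf{\alpha_i}$.
\end{proof}

If $0\ne x\in V$, then $v\mapsto[v,x]$ is injective on $L_j$ for $j\ge2$ and has kernel $\langle x\rangle$ on $L_1$. Indeed, the centralizer of $x$ in the free associative algebra consists of the polynomials in $x$. The same holds over $\overline{\F}_p$. Put $l_1'=d-1$ and $l_j'=l_j$ for $j\ge2$, so that $l_j'$ is non-decreasing, and define
\[
\kappa_i=l'_{i-1}+l'_{i-3}+l'_{i-5}+\cdots,
\]
the sum running over positive indices. Then $\kappa_i\le\kappa_{i+1}$ and $\kappa_i+\kappa_{i+1}=d_i-1$, so
\begin{equation}\label{kappa}
(d_{i-1}-1)/2\le\kappa_i\le d_i/2\qquad(i\ge2).
\end{equation}

\begin{lem}\label{eigenlem}
Let $g\ne1$ be a semisimple element of $\GL(V)$ and let $i\ge2$. Every eigenspace of $g$ on $V_i$ has codimension at least $\kappa_i$. Consequently
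\[
e(g,V_i)\le e_i:=\qf{(d_i-\kappa_i)}+\qf{\kappa_i}.
\]
\end{lem}

\begin{proof}
Extend scalars, and choose an eigenvector $x\in V$ with eigenvalue $\mu\ne1$. Take a basis of eigenvectors of $L_j$; if $j=1$, take one containing $x$ and then discard $x$. The basis vectors $v$ and their brackets $[v,x]$ form $2l_j'$ independent eigenvectors in $L_j\oplus L_{j+1}$, and the eigenvalues of $v$ and $[v,x]$ differ by the factor $\mu$. So for any $\lambda$, at least $l_j'$ of them have eigenvalue different from $\lambda$. Now sum over $j=i-1,i-3,\dots$.
\end{proof}

\section{Counting Invariant Normal Subgroups}\label{s_normal}

In this section we prove Theorem~\ref{lengththm} for all but seven pairs $(d,n)$. Throughout, $\Gamma=F/F_{n+1}$. For a normal subgroup $K$ of $\Gamma$ put
\[
K^*=K^p[K,\Gamma],\qquad K(j)=(K\cap\Gamma_j)\Gamma_{j+1}/\Gamma_{j+1}\le V_j .
\]
We write $[M]$ for the multiset of composition factors of a module $M$, and add, subtract and compare these by multiplicities.

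\subsection{An Upper Bound}

\begin{lem}\label{embedlem}
Let $\sigma\in\Aut(\Gamma)$ have order prime to $p$, and let $2\le i\le n$. Let $K$ be a $\sigma$-invariant normal subgroup with $\Gamma_i\le K\le\Gamma_2$. Then $K/K^*$ is isomorphic to a $\langle\sigma\rangle$-submodule of $V_i$. The submodule is proper if $p$ is odd and $K\ne\Gamma_i$.
\end{lem}

\begin{proof}
We have $K^*\ge\Gamma_{i+1}$, and $K^*(j)\ge\pi K(j-1)$ for $3\le j\le i$. Since $\pi$ is injective and commutes with $\sigma$,
\[
[K/K^*]=\sum_{j=2}^i\bigl([K(j)]-[K^*(j)]\bigr)\le[K(2)]+\sum_{j=3}^i\bigl([K(j)]-[K(j-1)]\bigr)=[V_i].
\]
The modules are semisimple, so this gives the embedding.

Now let $p$ be odd and $K\ne\Gamma_i$. Then $W=K(i-1)$ is non-zero, again by the injectivity of $\pi$. Choose $w\in W$ whose highest non-zero Lie component has the largest possible degree. For some generator $x_j$, the bracket $[w,x_j]$ has a non-zero component of still higher degree. Thus
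\begin{equation}\label{strict}
\pi W+[W,V]\ne\pi W .
\end{equation}
The left side lies in $K^*(i)$, so the inequality above is strict.
\end{proof}

\begin{thm}\label{normalthm}
If $\sigma\in\Aut(\Gamma)$ has order prime to $p$, then $\Gamma$ has at most $\prod_{i=2}^nS(\sigma,V_i)$ normal subgroups that lie in $\Gamma_2$ and are $\sigma$-invariant.
\end{thm}

\begin{proof}
Such a subgroup $N$ is the last term of the chain $\Gamma_2=N\Gamma_2\ge N\Gamma_3\ge\cdots\ge N\Gamma_{n+1}$. If $K=N\Gamma_i$, then $K^*\le N\Gamma_{i+1}\le K$. So, given $K$, the next term corresponds to a submodule of $K/K^*$. By Lemma~\ref{embedlem} there are at most $S(\sigma,V_i)$ of these.
\end{proof}

\subsection{A Proof of Theorem~\ref{lengththm} for All but Seven Pairs}

Define
\[
\Delta_n=\qf{d_n}-(e_2+\cdots+e_n).
\]
By Lemma~\ref{growthlem}, $d_1+\cdots+d_n\le3d_n$. Combining (\ref{total}), Lemmas~\ref{sigmalem}, \ref{sublem} and~\ref{eigenlem}, and Theorem~\ref{normalthm}, we obtain
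\begin{equation}\label{master}
1-r_{p,d,n}\le2d^3\,2^{3d_n}(\log_2p)\,p^{d^2+d-1-\Delta_n}.
\end{equation}
Lemma~\ref{deltalem} gives $\Delta_n\ge d_nd_{n-1}/64-d_n/4$. Since $d^2\le2d_n$, the right side of (\ref{master}) is at most $p^{-d_nd_{n-1}/64+O(d_n)}$, with an absolute constant. As $d_{n-1}\to\infty$ when $d+n\to\infty$, this proves the upper bound in part (b).

For the lower bound let $p$ be odd. The scalar $-1$ acts on $L_j$ as $(-1)^j$, so its eigenspaces on $V_n$ have dimensions $a$ and $b$ with $a+b=d_n$ and $b\le d_{n-1}$. It fixes at least
\[
p^{\qf{a}+\qf{b}}\ge p^{d_n^2/4-d_nd_{n-1}/2-1/2}
\]
subspaces. Each gives a $p'$-symmetric group, and each group arises at most $p^{d^2}$ times. On the other hand, Theorem~\ref{normalthm} with $\sigma=1$ and Lemma~\ref{growthlem} give
\[
T_{p,d,n}\le2^{3d_n}p^{d_n^2/4+d_{n-1}^2/2}\le 2^{3d_n}p^{d_n^2/4+d_nd_{n-1}/3}.
\]
Hence $1-r_{p,d,n}\ge p^{-5d_nd_{n-1}/6-O(d_n)}$, which completes part (b).

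By part (b), only finitely many pairs $(d,n)$ remain in part (a). It is enough to prove $1-r_{p,d,n}=O(p^{-1}\log p)$ for each of them separately. This follows from (\ref{master}) whenever $\Delta_n\ge d^2+d$. By Lemma~\ref{deltalem}, that inequality holds unless $(d,n)$ is one of
\begin{equation}\label{seven}
(2,2),\ (3,2),\ (4,2),\ (5,2),\ (6,2),\ (2,3),\ (2,4).
\end{equation}

\section{Counting Submodules in the Remaining Cases}\label{s_small}

We now finish the proof of Theorem~\ref{lengththm} by treating the pairs (\ref{seven}). Except in the case $(2,2)$ we may assume that $p$ is large. An orbit of $\GL(V)$ contributes $|\GL(V)|$ to the sum of the orders of the stabilizers of its points. Hence the number of orbits on subspaces of $V_n$ with non-trivial stabilizer is at most
\begin{equation}\label{burnside}
\frac{2}{|\GL(V)|}\sum_{h\ne1}S(h,V_n).
\end{equation}

\subsection{Length Two with Four, Five or Six Generators}

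Here every subgroup $N\le\Gamma_2$ is a subspace of $V_2$. By (\ref{total}) and (\ref{burnside}), it suffices to show that $\sum_{h\ne1}S(h,V_2)=O(p^{\qf{d_2}-1})$. The values of $\qf{d_2}$ for $d=4,5,6$ are $25,56,110$.

Write $V_2=V\oplus\Lambda^2V=\Lambda^2(V\oplus\F_p)$. Let $\beta=(\beta_1\ge\dots\ge\beta_t)$ be the type of $\tilde h=h\oplus1$ on $V\oplus\F_p$, and put $c=\sum\beta_i^2$. If $h\ne1$ then $t\ge2$.

First, every eigenspace of $h$ on $V_2$ has dimension at most $c/2$. To see this, let the Jordan blocks of $\tilde h$ have sizes $a_i$ and eigenvalues $\lambda_i$. For large $p$, the Clebsch--Gordan formula shows that the $\mu$-eigenspace on the exterior square has dimension
\[
\sum_{i<j,\ \lambda_i\lambda_j=\mu}\min(a_i,a_j)+\sum_{\lambda_i^2=\mu}\lfloor a_i/2\rfloor\le\frac12\sum_{\lambda}\sum_{s\ge1}\beta_{\lambda,s}\,\beta_{\mu/\lambda,s}\le\frac c2 .
\]
Here $\beta_{\lambda,s}$ is the number of blocks with eigenvalue $\lambda$ and size at least $s$; these numbers are the parts of $\beta$.

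Second, the number of $h$ giving a type $\beta$ is $O(p^f)$, where $f=d^2-c+2\beta_1+t-2$. Indeed, $h$ has at most $t-1$ distinct eigenvalues other than $1$, so it lies in one of $O(p^{t-1})$ conjugacy classes. Its centralizer has dimension $c-2\dim\ker(h-1)-1\ge c-2\beta_1+1$. We may also always take $f=d^2$.

These two bounds give the following table.
\begin{center}
\begin{tabular}{|c|ccccc|ccc|cc|}
\hline
$d$ & \multicolumn{5}{c|}{$4$} & \multicolumn{3}{c|}{$5$} & \multicolumn{2}{c|}{$6$}\\
\hline
$\beta$ & $4,1$ & $3,2$ & $3,1,1$ & $2,2,1$ & other & $5,1$ & $4,2$ & other & $6,1$ & other\\
$c\le$ & 17 & 13 & 11 & 9 & 7 & 26 & 20 & 18 & 37 & 29\\
$e(h,V_2)\le$ & 17 & 13 & 12 & 9 & 6 & 43 & 31 & 29 & 83 & 61\\
$f$ & 7 & 9 & 12 & 12 & 16 & 9 & 13 & 25 & 11 & 36\\
\hline
\end{tabular}
\end{center}
In every column $e+f<\qf{d_2}$. By Lemma~\ref{sublem}, $1-r_{p,d,2}=O(1/p)$ for $d=4,5,6$.

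\subsection{Two Generators and Length Four}

Let $d=2$, so that $d_2,d_3,d_4=3,5,8$. If $h$ has eigenvalues $\lambda,\mu$ on $V$, then its eigenvalues on $V_3$ are
\[
\lambda,\quad\mu,\quad\lambda\mu,\quad\lambda^2\mu,\quad\lambda\mu^2.
\]
Three of these can agree only if $\lambda=1$, or $\mu=1$, or $\lambda=\mu=\pm1$. It follows that for semisimple $h\ne1$,
\begin{equation}\label{e3}
e(h,V_3)=4\ \text{ if }h=-1,\qquad e(h,V_3)=3\ \text{ if $h$ is a reflection},\qquad e(h,V_3)\le2\ \text{ if }h^2\ne1 .
\end{equation}

Let $n=4$. We have $T_{p,2,4}\ge p^{12}$, and $|\Sigma|=O(p\log p)$. For $\sigma\in\Sigma$, Lemma~\ref{eigenlem} shows that $e(\sigma,V_2)\le1$ and that the multiplicities on $V_4$ are at most $5$. So there are $O(p^8)$ invariant subgroups $N\le\Gamma_4$.

If $N\not\le\Gamma_4$, the last step in the proof of Theorem~\ref{normalthm} takes place in a proper submodule $M$ of $V_4$, by Lemma~\ref{embedlem}. Thus $e(\sigma,M)\le7$. If $\sigma$ induces $-1$, its type on $V_4$ is $(4,4)$, and so $e(\sigma,M)\le6$. By (\ref{e3}), the number of such $N$ is $O(p^{1+4+6})$ for the scalar $-1$, is $O(p^{1+3+7})$ for the reflection, and is $O(p^{1+2+7})$ for each of the other members of $\Sigma$. Altogether there are $O(p^{11}\log p)$ groups that are $p'$-symmetric, as required.

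\subsection{Two Generators and Length Three}

Here $T_{p,2,3}\ge p^2$. We show that only $O(p)$ of the groups are $p'$-symmetric.

First consider $N\le\Gamma_3$. We claim that $\sum_{h\ne1}S(h,V_3)=O(p^5)$, so that (\ref{burnside}) is $O(p)$. The $O(p^4)$ elements with five distinct eigenvalues on $V_3$ contribute $O(1)$ each. Every other semisimple element satisfies one of finitely many non-trivial relations $\lambda^i\mu^j=1$, so these elements form $O(p)$ classes, each of size $O(p^2)$. By (\ref{e3}) they contribute $O(p^5)$, including the involutions. A non-semisimple element with eigenvalue $\lambda$ has Jordan blocks of sizes $2,1,2$ on $V_3$, with eigenvalues $\lambda,\lambda^2,\lambda^3$. There are $O(p^3)$ of these with $\lambda\ne1$, for which $e\le2$, and $O(p^2)$ with $\lambda=1$, for which $e=3$. This proves the claim.

Next we show that the subgroups $N\not\le\Gamma_3$ give only $O(p)$ groups in all. Put $W=N(2)\ne0$ and $U=N\cap\Gamma_3$. Then $U$ contains $U_0=\pi W+[W,V]$, and $|\Gamma/N|=p^{10-\dim W-\dim U}$. There are $O(p)$ groups of order at most $p^5$ (see~\cite{nov}), so by (\ref{strict}) we may assume that $\dim W=1$ and $\dim U\le3$.

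Write $x,y$ for the generators. After applying an automorphism, $W$ is spanned by one of $w=y^p[x,y]$, $w=[x,y]$, $w=y^p$. Then $N=\langle wz\rangle U$ for some $z\in V_3$. For $u,u'\in\Gamma_2$, the automorphism $x\mapsto xu$, $y\mapsto yu'$ fixes $V_3$ pointwise, multiplies $y^p$ by $u'^p$, and multiplies $[x,y]$ by $[u,y][x,u']$.

\medskip\noindent\emph{Case 1: $w=y^p[x,y]$.} Here $\dim U_0=3$, so $U=U_0$. The elements $u'^p[u,y][x,u']$ fill $V_3$, as one sees by taking $u=x^p,[x,y]$ and $u'=x^p,y^p,[x,y]$ in turn. So we may take $z=1$, and there is one group.

\medskip\noindent\emph{Case 2: $w=[x,y]$.} Here $U=U_0=L_2\oplus L_3$, and $z$ matters only as an element of $V_3/U\cong V$. An automorphism inducing $h\in\GL(V)$ replaces $z$ by $(\det h)^{-1}hz$. So there are at most two groups.

\medskip\noindent\emph{Case 3: $w=y^p$.} Now $V_3/U_0$ has basis $x^{p^2},[x,y,x],[x,y,y]$. The automorphism $x\mapsto x^\lambda$, $y\mapsto y^\mu$ preserves $W$ and scales this basis by $\lambda,\lambda^2\mu,\lambda\mu^2$. These automorphisms have $O(1)$ orbits on the subspaces $U/U_0$ of dimension at most $1$. Fix $U$. The automorphisms $y\mapsto yu'$ show that $z$ matters only in $V_3/(U+\pi V_2)$, which is a quotient of $L_3$. If this quotient has dimension $1$, there are $p$ choices for $z$. Otherwise $U$ is $U_0$ or $\pi V_2$, and is preserved by the diagonal automorphisms. These multiply the two coordinates of $z$ by $\lambda^2$ and $\lambda\mu$, leaving $O(1)$ orbits.

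\medskip
Hence $1-r_{p,2,3}=O(1/p)$, and Theorem~\ref{lengththm}(a) is proved.

\subsection{The Two Exceptions}

Let $d=n=2$ and let $p$ be odd. A line in $V_2=V\oplus\Lambda^2V$ lies in $\langle x\rangle\oplus\Lambda^2V$ for a suitable basis $x,y$ of $V$, and so it is fixed by $\diag(-1,1)$. A plane is the kernel of a linear form, and we can choose the basis so that the form vanishes at $y$. Then $\diag(-1,1)$ multiplies the form by $-1$ and fixes the plane. Thus $r_{p,2,2}=0$.

Let $d=3$ and $n=2$. The number of orbits whose stabilizer is a $p$-group is at most $|\GL(V)|^{-1}\sum_uS(u,V_2)$, summed over the unipotent elements $u$. On $V_2$, the identity has type $(6)$, the $O(p^4)$ transvections have type $(4,2)$, and the $O(p^6)$ regular unipotent elements have type $(2,2,2)$. Each kind contributes $O(p^9)$ to the sum, so there are $O(1)$ such orbits.

On the other hand, the matrices $\diag(t,1,t^{-1})$ with $t\ne0,\pm1$ represent $(p-3)/2$ classes, with centralizers of order $(p-1)^3$. Each has three eigenspaces of dimension $2$ on $V_2$ and so fixes $(p+3)^3$ subspaces. The Cauchy--Frobenius Lemma gives $T_{p,3,2}\ge(p-3)/2$. Hence $r_{p,3,2}=O(1/p)$, and the proof of Theorem~\ref{lengththm} is complete.

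\section{Constructing Groups of a Given Order}\label{s_lower}

This section proves the lower bounds needed for Theorems~\ref{orderthm} and~\ref{countthm}. Here and in Section~\ref{s_upper}, $d$ is fixed, implied constants depend only on $d$, and all estimates are uniform in $p$.

\subsection{A Free Module Inside the Free Group}

Let $A_k$ be the free associative $\F_p$-algebra on $X_1,\dots,X_d$, modulo all words of length $k$. Let $J$ be its ideal generated by the $X_i$, and let $t_k=\dim A_k=1+d+\cdots+d^{k-1}$. The Magnus map $x_i\mapsto1+X_i$ identifies $A_k$ with the quotient of $\F_pF$ by the $k$-th power of the augmentation ideal. Let $\tau$ be the automorphism of $F$ that interchanges $x_1$ and $x_2$. It acts on $A_k$ by interchanging $X_1$ and $X_2$.

\begin{lem}\label{freelem}
Let $n$ be sufficiently large in terms of $d$ and $k$. There are normal subgroups $R'\le R\le F_2$ of $F$ such that $|F:R|\le p^{8l_n}$ and $R/R'$, under conjugation, is a free $A_k$-module $T\otimes A_k$ with $\dim T\ge l_n/3$. If $p$ is odd, we may also arrange that $R$ and $R'$ are $\tau$-invariant and that $\tau$ acts on $T\otimes A_k$ as $\varepsilon\otimes\tau$ for a sign $\varepsilon$.
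\end{lem}

\begin{proof}
For $n\ge\max(k,3)$ the group $F_n/F_{n+k}$ is abelian. Since $\pi$ is injective, the kernel of its $p$-th power map is exactly $V_{n+k-1}$. So the cokernel $P=F_n/F_n^pF_{n+k}$ is elementary abelian of dimension $d_{n+k-1}$, and it is an $A_k$-module.

Let $M$ be the image of $\gamma_n(F)$ in $P$, and let $R$ be the preimage of $M$ in $F$. By Proposition~\ref{facts}(1), $F_{n+1}\le F_n^p\gamma_{n+1}(F)\le R$. Hence $|F:R|\le p^{d_1+\cdots+d_n}\le p^{8l_n}$ by Lemma~\ref{growthlem}. Also $P/M$ is the quotient of $V_n$ by the image of $\gamma_n(F)$, so it has dimension $d_{n-1}$. By Witt's formula $l_{n+1}/l_n\to d$, and therefore
\[
\dim M=l_n+\cdots+l_{n+k-1}=(1+o(1))\,t_kl_n\qquad(n\to\infty).
\]

Choose a complement $T_0$ to $MJ$ in $M$, and take it $\tau$-invariant if $p$ is odd. Since $M/MJ$ is a quotient of $\gamma_n(F)/\gamma_{n+1}(F)$, we have $\dim T_0\le l_n$. The natural map $T_0\otimes A_k\to M$ is onto. So $\dim T_0=(1-o(1))l_n$, and the kernel $U$ has dimension $o(l_n)$.

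Write each element of $U$ as $\sum_w t_w\otimes w$, the sum being over the $t_k$ words $w$. Let $T_1$ be the span of all the coefficients $t_w$ that occur. Then $\dim T_1\le t_k\dim U=o(l_n)$ and $U\le T_1\otimes A_k$. Thus $M$ maps onto the free module $(T_0/T_1)\otimes A_k$.

For $p=2$ take $T=T_0/T_1$. For odd $p$ the space $T_1$ is $\tau$-invariant, and we take $T$ to be the quotient of $T_0/T_1$ by the smaller of the two eigenspaces of $\tau$. In both cases let $R'$ be the kernel of $R\to T\otimes A_k$.
\end{proof}

\subsection{Counting Its Submodules}

\begin{thm}\label{lowerthm}
We have $f_d(p^m)\ge p^{(d-1)m^2/2-o(m^2)}$. If $p$ is odd, at least $p^{m^2/4-o(m^2)}$ of the $2$-generator groups of order $p^m$ are $p'$-symmetric.
\end{thm}

\begin{proof}
Fix $k>24d$ and let $m$ be large. Let $n$ be least with $l_n\ge3m/k$. Then $l_n\le dl_{n-1}<3dm/k$. In Lemma~\ref{freelem} we therefore have $\dim T\ge m/k$ and $|F:R|=p^{m_0}$ with $m_0\le24dm/k$. Every submodule of codimension $m-m_0$ in $T\otimes A_k$ gives a normal subgroup $N\le F_2$ of index $p^m$ in $F$. A given group of order $p^m$ arises as $F/N$ for at most $p^{dm}$ subgroups $N$. So it suffices to count submodules.

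Write $m-m_0=b_1+\cdots+b_k$ with $b_1\ge\cdots\ge b_k\ge b_1-1$. Let $E=E_1\oplus\cdots\oplus E_k$ be a vector space with $\dim E_j=b_j$. Since $b_1\le\dim T$, we can fix a linear surjection $T\to E_1$. Make $E$ an $A_k$-module by letting each $X_i$ map each $E_j$ into $E_{j+1}\oplus\cdots\oplus E_k$. Fix the components $E_j\to E_{j+1}$ of the $X_i$ once and for all, in such a way that their images span $E_{j+1}$. Choose all the other components freely. The number of choices is $p^{\,dB}$, where
\[
B=\sum_{j\ge i+2}b_ib_j=m^2/2-O(m^2/k).
\]
For every choice we have $EJ^j=E_{j+1}\oplus\cdots\oplus E_k$, and so $T\otimes A_k\to E$ is onto.

If two choices give the same kernel, the second module structure is obtained from the first by a linear automorphism of $E$ preserving this filtration. There are at most $p^{\sum_{i\le j}b_ib_j}\le p^{m^2/2+O(m^2/k)}$ such automorphisms. So we obtain at least $p^{(d-1)m^2/2-O(m^2/k)}$ submodules. As $k$ is arbitrary, the first statement follows.

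Now let $d=2$ and let $p$ be odd. Let $\tau$ act on $E_1$ as $\varepsilon$. For $j\ge2$ let it act on $E_j$ with $(+1)$- and $(-1)$-eigenspaces of dimensions $\lceil b_j/2\rceil$ and $\lfloor b_j/2\rfloor$. We consider only the structures in which $Y=X_1+X_2$ commutes with $\tau$ and $Z=X_1-X_2$ anticommutes with it. The spanning condition can still be met: $Y$ and $Z$ can map $E_1$ onto the two eigenspaces of $E_2$, and $Y$ can map $E_j$ onto $E_{j+1}$ for $j\ge2$.

For $j\geq i+2$, the components $E_i\to E_j$ of $Y$ and $Z$ together have $b_ib_j$ free entries, so there are $p^B$ choices. Each map $T\otimes A_k\to E$ now commutes with $\tau$. Hence two choices with the same kernel differ by an automorphism of $E$ that preserves the filtration and commutes with $\tau$. Both eigenspaces of $\tau$ on $E$ have dimension $m/2+O(m/k)$, so there are at most $p^{m^2/4+O(m^2/k)}$ of these. We obtain $p^{m^2/4-O(m^2/k)}$ subgroups $N$ that are $\tau$-invariant. Since $N\le F_2$, the automorphism that $\tau$ induces on $F/N$ has order $2$.
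\end{proof}

\section{Counting Groups of a Given Order}\label{s_upper}

We now bound the number of invariant normal subgroups of index $p^m$, and deduce Theorems~\ref{orderthm} and~\ref{countthm}. For $0\le z\le d$ put
\[
\theta(z)=\begin{cases}(d-1)/4&z\le1,\\ (d-2)/2&2\le z\le d-1,\\ (d-1)/2&z=d.\end{cases}
\]

\subsection{A Combinatorial Lemma}

For a finitely supported function $\rho$, let $|\rho|$ be the sum of its values. Let $\mathbf 1_\chi$ be the indicator function of a point $\chi$.

\begin{lem}\label{gamelem}
Let $v_1,\dots,v_d$ and $\chi_1,\dots,\chi_b$ be elements of an abelian group, with exactly $z$ of the $v_i$ equal to $1$. Let $\rho_0,\dots,\rho_b$ be non-negative, finitely supported functions on the group such that
\begin{equation}\label{step}
\rho_l=\rho_{l-1}-\mathbf 1_{\chi_l}+\sum_{i=1}^d\mathbf 1_{\chi_lv_i}\qquad(1\le l\le b).
\end{equation}
Suppose that $|\rho_0|\le(d-1)a/2$, and put $m=a+b$. Then
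\[
\sum_{l=1}^b\rho_{l-1}(\chi_l)\le\theta(z)m^2+O(m).
\]
\end{lem}

\begin{proof}
Suppose first that $z\ge2$. A step raises any one value by at most $\max(z-1,d-z)\le2\theta(z)$. So the sum is at most $(d-1)ab/2+\theta(z)b^2$. This is at most $\theta(z)m^2$, because $\theta(z)\ge(d-1)/4$.

Now let $z\le1$, and put $\delta=(d+1)/2-z\ge(d-1)/2$. Define
\[
y_l(\psi)=\rho_l(\psi)-|\rho_l|/2,\qquad \xi_l=\max\bigl(0,\max_\psi y_l(\psi)\bigr),\qquad h_l=\xi_l^2/(2\delta).
\]
Since $\rho_l\ge0$, we have $y_l(\psi)+y_l(\psi')\le0$ whenever $\psi\ne\psi'$. Step $l$ lowers $y(\chi_l)$ by exactly $\delta$ and raises every other value of $y$ by at most $\delta$. Write $\xi=\xi_{l-1}$ and $y=y_{l-1}(\chi_l)$.
\begin{itemize}
\item If $y>0$, then $\xi=y$ and all other values of $y_{l-1}$ are at most $-\xi$. So $\xi_l\le|\xi-\delta|$, and $h_l\le h_{l-1}-\xi+\delta/2$.
\item If $y\le0$, then $y\le-\xi$ and $\xi_l\le\xi+\delta$. So $h_l\le h_{l-1}+\xi+\delta/2$.
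\end{itemize}
In both cases $y\le h_{l-1}-h_l+\delta/2$. We sum over $l$, using $|\rho_{l-1}|\le(d-1)(a/2+l-1)$ and $h_0\le(d-1)a^2/16$. This gives
\[
\sum_{l=1}^b\rho_{l-1}(\chi_l)\le(d-1)\Bigl(\frac{ab+b^2}{4}+\frac{a^2}{16}\Bigr)+\frac{\delta b}2\le\frac{d-1}4m^2+O(m).\qedhere
\]
\end{proof}

\subsection{An Upper Bound}

We use three standard facts about homology, all natural with respect to automorphisms; see~\cite{sta}. Let $H=F/K$ be a finite $p$-group with $K\le F_2$, and write $H_2(H)=H_2(H,\Z)$.
\begin{itemize}
\item By Hopf's formula, $K/K^p[K,F]\cong H_2(H,\F_p)$. By the universal coefficient theorem, this space has a subspace $H_2(H)/pH_2(H)$ of codimension $d$.
\item If $H$ is abelian, then $H_2(H)=\Lambda^2H$. If $H$ has order $p^a$ and cyclic factors of orders $p^{a_1},\dots,p^{a_d}$, then $\log_p|H_2(H)|=\sum_{i<j}\min(a_i,a_j)\le(d-1)a/2$.
\item If $Z\le[H,H]$ is central and elementary abelian, then Ganea's sequence
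\begin{equation}\label{ganea}
Z\otimes V\to H_2(H)\to H_2(H/Z)\to Z\to0
\end{equation}
is exact.
\end{itemize}

\begin{thm}\label{upperthm}
Let $\Gamma=F/F_{m+1}$. Let $\sigma\in\Aut(\Gamma)$ be the identity or have prime order $q\ne p$, and let $z$ be the dimension of its fixed space on $V$. The number of $\sigma$-invariant normal subgroups $N\le\Gamma_2$ of index $p^m$ in $\Gamma$ is at most $p^{\theta(z)m^2+O(m)}$.
\end{thm}

\begin{proof}
Given $N$, put $K_0=N[\Gamma,\Gamma]$, and write $|\Gamma:K_0|=p^a$ and $b=m-a$. Choose a chain $K_0>K_1>\cdots>K_t=N$ of $\sigma$-invariant normal subgroups such that each $Z_j=K_{j-1}/K_j$ is central in $\Gamma/K_j$ and is a simple $\F_p\langle\sigma\rangle$-module. List the eigenvalues of $\sigma$ on $Z_1,Z_2,\dots$ in turn as $\chi_1,\dots,\chi_b$. The eigenvalues on $Z_j$ form the $j$-th \emph{block} of the list. They are distinct, and they form one Galois orbit.

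There are at most $2^a$ abelian groups of order $p^a$, so there are $p^{O(m)}$ possibilities for $K_0$. The $\chi_l$ are $q$-th roots of unity and $q<p^d$, so there are $p^{O(m)}$ possible lists (and only one for each $b$ if $\sigma=1$). Fix $K_0$ and a list that occurs with it. The list determines the isomorphism types of the $Z_j$.

Let $v_1,\dots,v_d$ be the eigenvalues of $\sigma$ on $V$. Let $\rho_0(\chi)$ be the multiplicity of the eigenvalue $\chi$ on the composition factors of $H_2(\Gamma/K_0)$, so that $|\rho_0|\le(d-1)a/2$. Define $\rho_1,\dots,\rho_b$ by (\ref{step}). By (\ref{ganea}),
\[
[H_2(\Gamma/K_j)]\le[H_2(\Gamma/K_{j-1})]-[Z_j]+[Z_j\otimes V].
\]
By induction, if $l$ is the last index in the $j$-th block, then $\rho_l$ is an upper bound for the multiplicities on $H_2(\Gamma/K_j)$. Also $Z_j$ is a quotient of $H_2(\Gamma/K_{j-1})$, and its eigenvalues are distinct. Hence $\rho_l\ge0$ for every $l$, including those inside a block. For the same reason, $\rho(\chi_l)$ does not decrease between the start of the block containing $l$ and step $l-1$.

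Given $K_{j-1}$, the subgroup $K_j$ is the kernel of a module homomorphism from $M=K_{j-1}/K_{j-1}^*$ to $Z_j$. Here $M$ is a quotient of $H_2(\Gamma/K_{j-1},\F_p)$. So for $l$ in the $j$-th block, $\chi_l$ has multiplicity at most $\rho_{l-1}(\chi_l)+d$ on $M$. The dimension of $\Hom_{\langle\sigma\rangle}(M,Z_j)$ over $\F_p$ is the sum of these multiplicities over the block. Therefore the number of chains is at most $p$ to the power $\sum_{l=1}^b(\rho_{l-1}(\chi_l)+d)$, and Lemma~\ref{gamelem} finishes the proof.
\end{proof}

\subsection{Proofs of Theorems~\ref{orderthm} and~\ref{countthm}}

A group of order $p^m$ has lower $p$-length at most $m$. So Theorem~\ref{upperthm} with $\sigma=1$ recovers the upper bound in (\ref{jaikin}), uniformly in $p$. Together with Theorem~\ref{lowerthm}, this proves Theorem~\ref{countthm}.

Next apply Theorem~\ref{upperthm} to each member of the set $\Sigma$ of Lemma~\ref{sigmalem}. These act non-trivially on $V$, so $z\le d-1$. Hence at most $p^{\theta m^2+O(m)}$ of the $d$-generator groups of order $p^m$ are $p'$-symmetric, where
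\[
\theta=\max\Bigl(\frac{d-1}4,\frac{d-2}2\Bigr)=\frac{d-1}2-c_d .
\]
Dividing by $f_d(p^m)$ gives the inequality in Theorem~\ref{orderthm}.

For odd $p$ the exponent $\theta$ is attained. When $d=2$, this is the second statement of Theorem~\ref{lowerthm}. When $d\ge3$, consider the groups $C_p\times H$, where $H$ has $d-1$ generators and order $p^{m-1}$. They are $p'$-symmetric, and distinct $H$ give distinct groups by the Krull--Schmidt theorem. By Theorem~\ref{countthm} there are $p^{(d-2)m^2/2+o(m^2)}$ of them. This proves Theorem~\ref{orderthm}.

\section{Concluding Remarks}

The groups counted in (\ref{total}) have lower $p$-length exactly $n$. So part (a) and the upper bound in part (b) of Theorem~\ref{lengththm} also hold for groups of length exactly $n$. In the same way, Theorem~\ref{orderthm} holds for groups of order at most $p^m$.

The constants in Theorem~\ref{lengththm}(b) are not the best possible, and we do not claim that the rate in Theorem~\ref{orderthm} is sharp for $p=2$. In its range, the proof in~\cite{hm} shows more than we do, namely that $\Aut(G)$ almost always acts trivially on $G/G_2$. Our method considers only automorphisms of order prime to $p$. Finally, Theorem~\ref{orderthm} concerns bounded $d$, while the results of~\cite{sx,lq} concern $d$ near $2m/3$. We do not know what happens for other rates of growth.

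\begin{question}
Does $s_{p,d,m}$ tend to $1$ as $m-d\to\infty$, uniformly for $d\ge2$?
\end{question}

\appendix
\section{Numerical Estimates}\label{a_estimates}

This appendix proves the inequalities for $d_n$ and $\Delta_n$ used in Sections~\ref{s_normal} and~\ref{s_lower}.

\begin{lem}\label{growthlem}
We have $d_2\ge\frac32d_1$, and $d_n\ge\frac85d_{n-1}$ for $n\ge3$. Consequently $d_1+\cdots+d_n\le3d_n$ and $d_1^2+\cdots+d_n^2\le2d_n^2$ for all $n$, and $d_n\le\frac83l_n$ for $n\ge3$.
\end{lem}

\begin{proof}
The first claim holds because $d_2=d(d+1)/2$. The second says that $l_n\ge\frac35d_{n-1}$. This is true for $n=3$, since $l_3=(d^3-d)/3$. For $d=2$ it is true for $3\le n\le8$, since $l_1,\dots,l_8=2,1,2,3,6,9,18,30$. It passes from $n$ to $n+1$ whenever $l_{n+1}\ge\frac85l_n$. Witt's formula gives $d^n-2d^{\lfloor n/2\rfloor}\le nl_n\le d^n$, so
\[
\frac{l_{n+1}}{l_n}\ge\frac{dn}{n+1}\bigl(1-2d^{-\lceil(n+1)/2\rceil}\bigr).
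\]
The right side is at least $5/3$ if $d=2$ and $n\ge8$, or if $d\ge3$ and $n\ge3$. The remaining claims follow by summing geometric series and from $l_n=d_n-d_{n-1}$.
\end{proof}

\begin{lem}\label{deltalem}
For all $d,n\ge2$ we have $\Delta_n\ge d_nd_{n-1}/64-d_n/4$. Moreover, $\Delta_n\ge d^2+d$ unless $(d,n)$ is one of the pairs in (\ref{seven}).
\end{lem}

\begin{proof}
Put $y=d_{n-1}$ and $z=d_n$. From the definition of $e_n$,
\[
\qf{z}-e_n\ge\kappa_n(z-\kappa_n)/2-1/4 .
\]
For $n=2$ we have $\kappa_2=d-1$, so $\Delta_2\ge\bigl((d-1)(d^2-d+2)-1\bigr)/4$. This is positive, it implies the first claim for $n=2$, and it is at least $d^2+d$ when $d\ge7$.

For $n\ge3$, the same inequality and (\ref{kappa}) give
\begin{equation}\label{increment}
\Delta_n-\Delta_{n-1}=\qf{z}-e_n-\qf{y}\ge\frac{y(2z-3y)-2(z-y)-3}{8}.
\end{equation}
The right side increases with $z$, and $z\ge8y/5$. It is therefore at least $(y^2-6y-15)/40$, which is positive for $y\ge8$. It is also at least $yz/64-z/4$, since $2z-3y\ge z/8$.

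The only cases with $n\geq3$ and $y<8$ are $(d,n)=(2,3),(2,4),(3,3)$. For $d=2$ we have $e_2,\dots,e_5=1,4,8,29$, and so $\Delta_3,\Delta_4,\Delta_5=1,3,7$. For $d=3$ we have $e_2,e_3=5,32$, and so $\Delta_3=12$. Thus $\Delta_n$ is always non-negative, and the first claim follows from (\ref{increment}).

For the second claim, we have just seen that $\Delta_n\ge d^2+d$ for $(d,n)=(2,5)$ and $(3,3)$, and for $n=2$ and $d\ge7$. For $n=3$ and $d=4,5,6$, the pairs $(y,z)$ are $(10,30)$, $(15,55)$, $(21,91)$. Then (\ref{increment}) gives $\Delta_3\ge32,111,294$ respectively, each of which exceeds $d^2+d$. In all later steps $y\ge8$, so $\Delta_n$ keeps increasing.
\end{proof}

\end{document}
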